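# Simulating the Ising Model in Linear Time with a Certified Coarse-to-Fine Generator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generative networks can imitate the two-dimensional Ising model near criticality, but the evidence for their accuracy is numerical. Samplers with rigorous guarantees have a cost bound per spin that grows with the lattice at the critical point. Here we construct a simulator that produces an exact Boltzmann sample of the $N$-spin square lattice in $O(N)$ expected time, with free or periodic boundaries. The bound is uniform in the temperature, holds at the critical point, and includes the cost of finite-precision arithmetic. It improves on the $O(N^{3/2})$ operations of Pfaffian sampling. At fixed precision the simulator becomes a transpose convolutional generator with explicit weights and the temperature as an input. With $\sqrt N\,\mathrm{polylog}(N/\varepsilon)$ nonzero weights, this one network reproduces the full Boltzmann distribution to total variation distance $\varepsilon$ at every temperature.

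## I. Introduction

Drawing independent equilibrium configurations is a basic task of statistical physics. It is especially difficult at a continuous phase transition, where fluctuations extend over all length scales. Generative networks are attractive there because they map noise to a configuration in one pass. Liu, Rodrigues and Cai [1] trained a deep convolutional generative adversarial network [2] to produce $32\times32$ Ising states at a prescribed temperature. After filtering, the magnetization and energy histograms agreed with Monte Carlo data. Such agreement does not bound the error of the full distribution, nor does it show how the cost grows with the number of spins $N$.

Later developments include autoregressive networks [3], asymptotically unbiased estimators built on them [4], hierarchical and multilevel generators [5,6], and tensor-network proposals [7]. These methods reach larger lattices, but their efficiency at criticality is established by experiment.

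Rigorous results leave a gap at the same place. Exact sampling takes linear or nearly linear time at each fixed noncritical temperature [8,9]. At the critical point, local dynamics gives polynomial time [10], and Swendsen–Wang dynamics needs at least order $N\log N$ work per autocorrelation time [11]. For general ferromagnets, recent algorithms take nearly quadratic time at any fixed temperature [12], and nearly linear time up to the tree threshold [13], which lies inside the disordered phase of the square lattice. Pfaffian nested dissection samples planar models exactly in $O(N^{3/2})$ arithmetic operations [14–16]. The exponent for the underlying determinant can be lowered to half the matrix multiplication exponent, and for general weights this counting problem is as hard as dense determinants [17]. To our knowledge, no exact or approximate sampler has been proved to run in nearly linear time on the critical square lattice.

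In this work we obtain exact samples at constant expected cost per spin at all temperatures, together with a convolutional generator whose error is rigorously bounded. Several ingredients are borrowed. The order in which spins are drawn is that of [5,14,15], and the fermionic equations are classical [18–21]. Numerical analysis supplies the reduction to boundary equations [22–24], separable approximations by quadrature [25], sparse embeddings of structured matrices [26], and the idea of compressing nested dissection [27]. Refining a probability until it decides a random comparison is also standard [28]. The obstacle to combining them is that sampling changes the linear system at every step, at random, and may make it nearly singular. We bound its inverse on average, and give a fast update that certifies its own accuracy. We first derive the equations, then build the simulator, and finally state and prove its guarantees.

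## II. Ising model and its fermionic equations

Let $\Lambda$ be the $L\times L$ square lattice with free or periodic boundaries, where $L\ge3$ and $N=L^2$. For an edge $e=uv$ write $\eta_e=s_us_v$. The energy is $-J\sum_e\eta_e$ with $J>0$, and we set $x=\tanh(J/k_BT)\in(0,1)$. The Boltzmann distribution is

$$
P_B(s|T)=\frac{\prod_e(1+x\eta_e)}{Z_\Lambda(x)},\qquad Z_\Lambda(w)=\sum_s\prod_e(1+w_e\eta_e), \tag{1}
$$

where general edge weights $w_e\in[-1,1]$ are allowed in $Z_\Lambda$. Throughout, $C$ denotes absolute constants, and norms are Euclidean or operator norms.

Conditioning amounts to changing weights. For a set of edges $F$ and values $c\in\{\pm1\}^F$, let $w^c$ equal $c$ on $F$ and $x$ elsewhere. Since $\mathbf 1_{\eta=c}(1+x\eta)=\frac12(1+xc)(1+c\eta)$ on each edge, the model conditioned on $\eta_F=c$ has weights $w^c$, and

$$
P_B(\eta_F=c)=\pi(c)\frac{Z_\Lambda(w^c)}{Z_\Lambda(x)},\qquad \pi(c)=\prod_{e\in F}\frac{1+xc_e}{2}. \tag{2}
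$$

For any fixed signs $\tau_e=\pm1$, we also have

$$
\sum_c\pi(c)\,Z_\Lambda(\tau w^c)=Z_\Lambda(\tau x)\le Z_\Lambda(x). \tag{3}
$$

The equality holds because $Z_\Lambda$ is affine in each weight, and the inequality because it is a polynomial with nonnegative coefficients.

Consider now a rectangle $R$ with sites $(i,j)$, $m$ rows, and weights such that its partition function $Z_R(w)$ is positive. With Pauli matrices acting on one row and $|+\rangle=\sum_s|s\rangle$,

$$
Z_R(w)=\langle+|H_mV_{m-1}\cdots V_1H_1|+\rangle. \tag{4}
$$

The horizontal layers are $H_j=\prod_i(1+w\,\sigma^z_i\sigma^z_{i+1})$ and the vertical layers are $V_j=\prod_i[(1+w)+(1-w)\sigma^x_i]$, each factor carrying the weight of its own edge. Define

$$
\alpha_i=\sigma^x_1\cdots\sigma^x_{i-1}\sigma^z_i,\qquad \beta_i=\sigma^x_i\alpha_i,\qquad p_i=\alpha_i+\beta_i,\qquad q_i=\alpha_i-\beta_i. \tag{5}
$$

Distinct operators among the $\alpha_i,\beta_i$ anticommute. Moreover $\alpha_i^2=1$, $\beta_i^2=-1$ and $\alpha_{i+1}\beta_i=\sigma_i^z\sigma^z_{i+1}$, while $\sigma^x_ip_i=p_i=-p_i\sigma^x_i$ and $q_i\sigma^x_i=q_i=-\sigma^x_iq_i$. These relations give

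$$
\begin{aligned}
(\beta_i-w\alpha_{i+1})H&=H(\beta_i+w\alpha_{i+1}), & p_iV&=V(wp_i),\\
(\alpha_i-w\beta_{i-1})H&=H(\alpha_i+w\beta_{i-1}), & (wq_i)V&=Vq_i,
\end{aligned} \tag{6}
$$

where $w$ is the weight of the edge concerned and is zero for edges leaving $R$. The boundary vectors count as vertical layers of weight zero, since $p_i|+\rangle=0$ and $\langle+|q_i=0$.

Call the positions to the left and right of $H_j$ in Eq. (4) the slots $j^+$ and $j^-$. Fix a linear combination $\gamma$ of the $\alpha_i,\beta_i$, and attach it to one side of one layer, between that layer and the adjacent slot. Insert a second operator $\alpha_i$ in slot $j^\pm$, divide by $Z_R(w)$, and change the sign if the slot lies to the right of $\gamma$. Call the result $\alpha^\pm_{ij}$, and define $\beta^\pm_{ij},p^\pm_{ij},q^\pm_{ij}$ likewise. This gives a field $f=(\alpha^+,\alpha^-,\beta^+,\beta^-)$ on $R$. Define a square matrix $K$ on four-component fields by

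$$
(Kf)_{ij}=\begin{pmatrix}
\beta^+_{ij}-\beta^-_{ij}-w_{\rm E}(\alpha^+_{i+1,j}+\alpha^-_{i+1,j})\\
\alpha^+_{ij}-\alpha^-_{ij}-w_{\rm W}(\beta^+_{i-1,j}+\beta^-_{i-1,j})\\
p^-_{ij}-w_{\rm S}\,p^+_{i,j-1}\\
w_{\rm N}\,q^-_{i,j+1}-q^+_{ij}
\end{pmatrix}, \tag{7}
$$

with the weights of the four edges at $(i,j)$.

Each line of Eq. (7) comes from an identity $\phi X=X\phi'$ in Eq. (6), where $X$ is a layer. It therefore vanishes unless $\gamma$ is attached to $X$. In that case it equals the scalar anticommutator $\{\phi,\gamma\}$ if $\gamma$ is on the left, and $\{\phi',\gamma\}$ if $\gamma$ is on the right. Two consequences follow.

First, let $e$ join $(i,j)$ to $(i+1,j)$, and attach $\gamma=\beta_i$ to the left of $H_j$. Then

$$
Kf=d,\qquad \langle\eta_e\rangle=\alpha^+_{i+1,j}, \tag{8}
$$

where $d$ has only the entries $-2$ and $2w_e$, located at the endpoints of $e$.

Second, every unit source can be produced. Adding the fields for $\gamma=\beta_i$ on the two sides of $H_j$ gives the source $-4$ in the first line at $(i,j)$ and zero elsewhere. The choice $\gamma=\alpha_i$ gives $4$ in the second line. Attaching $q_i$ to the left of a vertical layer, or $p_i$ to its right, gives $4$ in the third or fourth line. Thus $K$ is invertible, and each entry of $K^{-1}$ is $\pm\frac14$ times a sum of at most two of these correlators.

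For periodic boundaries we need a variant on the whole lattice. Put $\Pi=\prod_i\sigma^x_i$ and $\alpha_{L+1}=-\alpha_1$. In $H_j$, represent the wrapping edge by $\alpha_{L+1}\beta_L=\Pi\sigma^z_L\sigma^z_1$. Separating the sectors $\Pi=\pm1$ gives

$$
Z_\times(w):=\mathrm{Tr}\,[V_LH_L\cdots V_1H_1]=\tfrac12\left(Z_{++}+Z_{+-}+Z_{-+}-Z_{--}\right). \tag{9}
$$

Here $Z_{\mu\mu'}$ is $Z_\Lambda(w)$ with $\eta_e$ multiplied by $\mu$ on horizontal wrapping edges and by $\mu'$ on vertical ones. Thus $Z_\times$ is the mass of a signed measure, symmetric under transposition, in which the product of $\eta$ along a row is $\mu$ and along a column is $\mu'$. Equation (2) holds for this measure with $Z_\times$ in place of $Z_\Lambda$.

Whenever $Z_\times(w)>0$, the derivation of $K$ also carries over, with $w$ replaced by $-w$ on wrapping edges in Eq. (7). The horizontal sign comes from $\alpha_{L+1}=-\alpha_1$, a convention we also use in Eq. (8). The vertical sign comes from moving an operator around the trace to the other side of $\gamma$.

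The marginal of this signed measure on the first row is nonnegative. Indeed, if $w=x$ off that row, then $H_1$ is positive semidefinite, and so is the palindromic product $V_LH_L\cdots H_2V_1$. Summing over rows with $\mu=-1$ shows that $Z_{-+}(x)\ge Z_{--}(x)$. Together with Eq. (3), this yields

$$
\tfrac12Z_\Lambda(x)\le Z_\times(x)\le\tfrac32Z_\Lambda(x). \tag{10}
$$

Next let $K_0$ be the operator (7) on the infinite plane with all weights equal to $x$. In Fourier space put $\zeta=e^{\mathrm ik_1}$ and $y_\pm=1\pm xe^{-\mathrm ik_2}$. The first two lines eliminate $\alpha^+-\alpha^-$ and $\beta^+-\beta^-$. The last two then act on $\alpha^++\alpha^-$ and $\beta^++\beta^-$ through

$$
\frac12\begin{pmatrix}y_--x\zeta y_+& y_--xy_+/\zeta\\ -\bar y_-+x\zeta\bar y_+&\bar y_--x\bar y_+/\zeta\end{pmatrix}.
$$

Including the factor $4$ from the change of variables, we find $\det K_0=\pm2D$, where

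$$
D=a(k_1)+a(k_2),\quad a(k)=a_0-a_1\cos k,\quad a_0=\tfrac12(1+x^2)^2,\quad a_1=2x(1-x^2). \tag{11}
$$

The adjugate therefore supplies an operator $K^\sharp$, with bounded coefficients and range one in each coordinate, such that $K^\sharp K_0=K_0K^\sharp=D$. Since $a_0-a_1=\frac12(x^2+2x-1)^2\ge0$ and $\frac12\le a_0\le2$, we have $k^2/20\le a(k)\le4$ on $[-\pi,\pi]$ at every temperature.

We now approximate $1/D$. For an integer $\kappa\ge1$ let $t_l=e^{l/\kappa}$, and define

$$
\hat g(k)=\frac1{2\pi\kappa}\sum_{|l|\le2\kappa^2}\ \sum_\pm\frac{t_l}{(a(k_1)\pm\mathrm it_l)(a(k_2)\mp\mathrm it_l)}. \tag{12}
$$

Partial fractions give $D\hat g=\varphi(a(k_1))+\varphi(a(k_2))$, where

$$
\varphi(a)=\frac1{2\pi\kappa}\sum_{|l|\le2\kappa^2}\mathrm{sech}(l/\kappa-\ln a).
$$

By Poisson summation, the same expression summed over all integers is $\frac12\sum_r\mathrm{sech}(\pi^2\kappa r)e^{2\pi\mathrm ir\kappa\ln a}=\frac12+O(e^{-\kappa})$. The omitted terms total at most $C\min\{1,e^{-2\kappa}(a+1/a)\}$. With $a=a(k)$, this integrates over $k$ to at most $Ce^{-\kappa}$. Hence every Fourier coefficient of $D\hat g-1$ is $O(e^{-\kappa})$. Writing $g$ for the convolution with symbol $\hat g$, and $G=gK^\sharp$, we obtain

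$$
GK_0=K_0G=1+E,\qquad |E_{uv}|\le Ce^{-\kappa}. \tag{13}
$$

This estimate is uniform in $x$ and includes the critical value $\sqrt2-1$.

The kernel of $g$ is a short sum of exponentials. The Fourier coefficients of $1/(a(k)+\mathrm it)$ are $\lambda^{|i|}/(\rho_+\rho_-)$, where $\rho_\pm=\sqrt{a_0\pm a_1+\mathrm it}$ are principal roots and $\lambda=(\rho_+-\rho_-)/(\rho_++\rho_-)$. Consequently

$$
g(i,j)=\sum_{\nu=1}^{O(\kappa^2)}g_\nu\,\lambda_\nu^{|i|}\,\bar\lambda_\nu^{|j|},\qquad |\lambda_\nu|<1,\quad 0<g_\nu\le1. \tag{14}
$$

The last bound follows from $g_\nu=|t|/(2\pi\kappa|\rho_+\rho_-|^2)$, $|\rho_-|^2\ge|t|$ and $|\rho_+|^2\ge\frac12$. All radicands and denominators have modulus between $e^{-C\kappa}$ and $e^{C\kappa}$. The parameters can therefore be computed to $O(\kappa)$ binary digits, from $O(\kappa)$ digits of $x$, in time polynomial in $\kappa$.

## III. Ising simulator with a coarse-to-fine generator

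We begin with an ideal simulator that uses exact real numbers. It fixes one spin by a fair coin and then fixes edges one at a time. At an edge $e$ it draws a uniform $U_e\in[0,1]$ and sets $\eta_e=+1$ if $U_e<P_e$, and $\eta_e=-1$ otherwise. Here $P_e=\frac12(1+\langle\eta_e\rangle)$ is computed with the current weights. It then replaces $w_e$ by $\eta_e$. A *stage* does this along one lattice line, called the cut, of a rectangle $R$.

With free boundaries, the simulator opens with four stages along the sides of $R=\Lambda$. With periodic boundaries, it samples the first row from the measure (9) and restarts if $\mu=-1$. The remaining conditional measure is nonnegative. It then samples the first column, and restarts from the beginning if $\mu'=-1$. By Eq. (10) each trial succeeds with probability at least $1/3$, and the accepted edges have the Boltzmann marginal. Cutting the torus along them leaves a square with a fixed perimeter.

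The simulator then proceeds in rounds. Each rectangle is cut horizontally through its middle, rounded to a lattice line, and both halves are cut vertically. A side of length one is not divided. Since the perimeter of $R$ is fixed, the Markov property allows $P_e$ to be computed within $R$ by Eq. (8). After at most $\lceil\log_2L\rceil$ rounds all spins are determined, and by the chain rule their distribution is $P_B$.

We now implement one stage at finite precision. Transpose $R$ if necessary so that the cut is horizontal, and let $n\ge2$ be the number of sites along its longer side. Choose an integer $b\ge\log_2(2n)$ and put

$$
\theta=2^{-b},\qquad \kappa=Ab,\qquad \delta=2^{-\kappa}. \tag{15}
$$

The letter $Q$ denotes quantities of the form $(2Anb)^C$, whose exponent may change from line to line. Since $n\le2^b$, we can fix the absolute integer constant $A$ so large that $Q\delta\le\theta^6$ for each of the finitely many $Q$ below. On any bounded enlargement of $R$, Eqs. (13) and (14) give $\|G\|\le Q$ and $\|E\|\le Q\delta$.

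Let $\Sigma$ consist of the sites on the four sides and on the cut. Let $\Sigma^+$ also include the outside neighbors of $R$ in the plane. Extend fields on $R$ by zero, and write

$$
K_0f=Kf+Wf. \tag{16}
$$

All fixed edges and all wrapping edges have their endpoints in $\Sigma$. Therefore $Wf$ depends only on the restriction $f_\Sigma$ and is supported in $\Sigma^+$, with $\|W\|\le C$. Applying $G$ shows that the solution of Eq. (8) satisfies

$$
f+Ef=G(d+Wf_\Sigma). \tag{17}
$$

We will accordingly solve $u=G(d+Wu)$ on $\Sigma^+$, for an unknown $u$ supported on $\Sigma$. This system is overdetermined, and the equations outside $R$ are needed in the stability proof below.

Equation (14) makes the system sparse. The field $\psi=K^\sharp(d+Wu)$ lives on the boundedly many rows and columns within distance two of the lines of $\Sigma$. Assign a site to its row if that row is among them, and to its column otherwise. For each such row $j_0$ and each $\nu$, introduce running sums with zero initial values,

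$$
\xi^{\to}(i)-\lambda_\nu\xi^{\to}(i-1)=\psi(i,j_0),\qquad 
\xi^{\gets}(i)-\lambda_\nu\xi^{\gets}(i+1)=\psi(i,j_0). \tag{18}
$$

Their contribution to $(g\psi)(i,j)$ is $g_\nu\bar\lambda_\nu^{|j-j_0|}[\xi^\to(i)+\lambda_\nu\xi^\gets(i+1)]$. Columns are treated in the same way, with $\lambda_\nu$ and $\bar\lambda_\nu$ exchanged.

Write all these recursions as $\mathcal C\xi=\mathcal S(d+Wu)$, and the total contribution on $\Sigma^+$ as $\mathcal R\xi$. Then $\mathcal R\mathcal C^{-1}\mathcal S=G$ on $\Sigma^+$. The matrices $\mathcal R,\mathcal S,\mathcal C,\mathcal C^{-1}$ have norm at most $Q$, the last because its nonzero entries are powers of $\lambda_\nu$ or $\bar\lambda_\nu$. For $z=(u,\xi)$ we arrive at the least-squares problem

$$
Bz\approx h,\qquad Bz=\begin{pmatrix}u-\mathcal R\xi\\ \mathcal C\xi-\mathcal SWu\end{pmatrix},\qquad h=\begin{pmatrix}0\\ \mathcal Sd\end{pmatrix}, \tag{19}
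$$

with normal matrix $M=B^\dagger B$.

To see the structure of $M$, call a coordinate exceptional if it is within four of the corresponding coordinate of a line of $\Sigma$. Unknowns at sites with two exceptional coordinates form a *border* of size $O(b^2)$. Every other unknown has exactly one nonexceptional coordinate, which we use as its label.

By Eq. (18), each row of $B$ involves only border unknowns and unknowns with a bounded range of consecutive labels. This remains true for wrapping edges, which preserve the nonexceptional coordinate. Group a bounded number of consecutive labels into each block, listing the abscissas first and the ordinates second. Then $M$ is block tridiagonal apart from its border, with $O(n)$ blocks of size $O(b^2)$.

Define the *window* of $e$ as the border together with a bounded, nonempty run of blocks covering the nonexceptional abscissas within distance four of $e$. We choose these runs to advance monotonically along the cut. If $n$ is bounded, the window may be taken to be the whole matrix. The window contains the support of $B^\dagger h$ and the component of $u$ required by Eq. (8). Changing $w_e$ alters only entries of $M$ with both indices in the window.

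Two sweeps therefore serve the whole cut. We first eliminate blocks from the right using the initial weights, storing the successive Schur corrections. We then move along the cut from the left, eliminating blocks as they leave the window. At each edge, the left correction and the stored right correction give the Schur complement of the current $M$ on the window. Solving this small system yields an estimate $\hat P_e$.

In these sweeps the entries of $B$ and $h$ are approximated to within $\delta$ by dyadic numbers. Each block elimination is performed in exact rational arithmetic, and its correction is rounded to a Hermitian matrix with precision $\delta$. The same elimination, continued through the window, is applied to $M-2\theta^2$ as a test. The routine *gives up* if any of the following occurs:

1. A pivot block is not positive definite.
2. A stored entry exceeds $1/\delta$ in modulus.
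3. The first $b$ digits of $U_e$ give a number within $2\theta$ of $\hat P_e$.

Otherwise it fixes $\eta_e$ by comparing those digits with $\hat P_e$. There are $O(n)$ steps, each on matrices whose size and bit length are polynomial in $b$. One run therefore costs $O(nb^C)$.

The *exact simulator* starts every stage at $b=\lceil\log_2(2n)\rceil$. Whenever the routine gives up, it doubles $b$ and repeats the stage with the same numbers $U_e$, revealing more of their digits. This test plays a different role from the output filter of [1]. It only raises the precision, and no configuration is discarded because of it.

The *convolutional generator* instead uses one value of $b$ throughout, and outputs arbitrary spins if the routine gives up. Take $L=2^k$ with periodic boundaries, or $L=2^k+1$ with free boundaries. In the periodic case it runs $b$ opening trials and keeps the first success.

At fixed $n$ and $b$, a stage is a predetermined sequence of $O(n)$ computations, each taking time polynomial in $b$. It is therefore a Boolean circuit of size $O(nb^C)$, whose inputs are the fixed edges, the noise bits and $O(b)$ digits of $x$. The identity $\mathrm{NAND}(v,v')=1-\max(0,v+v'-1)$ converts this circuit exactly into a sparse ReLU network with skip connections.

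At level $r$ the feature map has $2^r\times2^r$ cells. Each cell carries as channels the $4\ell$ perimeter spins of a square of side $\ell=2^{k-r}$, and receives fresh noise and the digits of $x$. One subnetwork, shared by all cells and hence composed of $1\times1$ convolutions, performs the three stages that fix the central cross. A $2\times2$ transpose convolution of stride two, with weights $0$ and $1$, then copies to each quadrant its perimeter. The number of spin channels halves as the resolution doubles, as in the architecture of [2]. After $k$ levels the spins are read from the unit cells.

## IV. Results and analysis

We count time on a random-access machine with $O(\log N)$-bit words and fair random bits. The temperature is supplied through approximations of $x$, with $b$ digits available in time polynomial in $b$. This holds, for example, at the critical point. Apart from this input cost, no constant depends on $T$.

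**Theorem 1.** *For every $L\ge3$ and $0<T<\infty$, with free or periodic boundaries, the exact simulator halts with probability one and outputs a configuration distributed exactly as $P_B(\cdot|T)$. Its expected running time is $O(N)$, with no preprocessing.*

**Theorem 2.** *Let $L=2^k$ with periodic boundaries or $L=2^k+1$ with free boundaries, and let $0<\varepsilon<\frac12$. For a suitable $b=O(\log(N/\varepsilon))$, the output distribution $P_G$ of the convolutional generator satisfies*

$$
\sup_{0<T<\infty}\ \frac12\sum_s\left|P_G(s|T)-P_B(s|T)\right|\le\varepsilon. \tag{20}
$$

*The generator has $k$ upsampling levels and $O(\sqrt N\,b^C)$ nonzero weights, which do not depend on $T$. One forward pass takes $O(Nb^C)$ operations.*

To prove both statements, we first bound $K^{-1}$ on average. We then show that the routine never returns a wrong answer and that it rarely gives up.

Fix a step of the ideal simulator, other than a periodic opening stage. The set $F$ of edges fixed so far is deterministic, and their values are distributed according to Eq. (2). The layers in Eq. (4) have nonnegative entries. The operators $\alpha_i,\beta_i$ are signed permutation matrices, whose entrywise absolute values are products of $\sigma^x$ matrices. The same is true of $p_i/2$ and $q_i/2$ in the sense that each is an average of two such signed matrices.

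Every slot adjoins a vertical layer or a boundary vector. Multiplying that layer by $\sigma^x_i$ reverses the sign of one weight, while a boundary vector is unchanged. Hence any correlator of two operators from among the $\alpha_i,\beta_i$ is bounded in modulus by

$$
Z_R(\tau w)/Z_R(w) \tag{21}
$$

for signs $\tau$ that do not depend on $w$.

If $R=\Lambda$, Eqs. (2) and (3) show that this ratio has mean at most one. Otherwise the perimeter of $R$ is fixed. If the product of $\tau$ around it is $-1$, the reversed constraints are inconsistent and the ratio vanishes. If the product is $+1$, flipping suitable perimeter spins makes $\tau=1$ on the perimeter without changing $Z_R(\tau w)$. Extend this $\tau$ by $1$ outside $R$. The ratio then equals $Z_\Lambda(\tau w)/Z_\Lambda(w)$, because the exterior contributes the same factor to both terms. Its mean is again at most one.

In a periodic opening stage, insert $\frac12(1+\Pi)+\frac12(1-\Pi)$ into the trace. The layers preserve parity and the two inserted operators reverse it, so within each sector every wrapping edge has a definite sign. The numerator is then a sum of four terms, each bounded in modulus by $\frac12Z_\Lambda(\tau w)$ for some fixed $\tau$. A trial reaches the values $c$ with probability $\pi(c)Z_\times(w^c)/Z_\times(x)$. By Eqs. (3) and (10), the mean modulus of the correlator is at most $2Z_\Lambda(x)/Z_\times(x)\le4$, where steps not reached count as zero.

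Since $K$ has at most $4n^2$ rows, the description of its inverse in Sec. II gives in all cases

$$
\mathbb E\,\|K^{-1}\|\le Cn^4. \tag{22}
$$

We next show that a completed run agrees with the ideal simulator. Rounding a Schur correction is equivalent to perturbing entries of the original matrix that have not yet been eliminated. The computed pivots are therefore the exact pivots of a Hermitian matrix within $Q\delta$ of the intended one. If the test passes at an edge, it follows that $M\ge2\theta^2-Q\delta\ge\theta^2$. The computed components of the solution are then within $Q\delta\theta^{-4}$ of those of the least-squares solution $z_0=M^{-1}B^\dagger h$.

Let $f$ be the true solution of Eq. (8), and put $z_*=(f_\Sigma,\ \mathcal C^{-1}\mathcal S(d+Wf_\Sigma))$. Equation (17) gives

$$
\|Bz_*-h\|\le Q\delta\|f\|,\qquad \|f\|\le Q(1+\|z_*\|). \tag{23}
$$

Since $M\ge\theta^2$, we also have $\|z_*\|\le\theta^{-1}(Q+Q\delta\|f\|)$. Substituting this and absorbing the small multiple of $\|f\|$ yields $\|f\|\le Q/\theta$. Thus

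$$
\|z_0-z_*\|\le\theta^{-1}\|Bz_*-h\|\le Q\delta\theta^{-2}. \tag{24}
$$

Altogether $|\hat P_e-P_e|\le Q\delta\theta^{-4}\le\theta$. Truncating $U_e$ changes it by at most $\theta$, so every comparison that the routine accepts has the same outcome as the ideal one. By induction along the cut, a run either gives up or returns exactly the ideal edges.

To estimate how often it gives up, we need a lower bound on $B$. Take any $u$ on $\Sigma$. Let $\Phi=GWu$ on the plane, and let $r=u-\Phi$ on $\Sigma^+$. Split $\Phi=\Phi_{\rm in}+\Phi_{\rm out}$ into its parts inside and outside $R$. By Eqs. (13) and (16), on $R$ we have

$$
K\Phi_{\rm in}=W(u-\Phi_{\rm in})+EWu-K_0\Phi_{\rm out}. \tag{25}
$$

The first term involves only $\Sigma$, where $u-\Phi_{\rm in}=r$. The last involves only the outside neighbors of $R$, where $\Phi_{\rm out}=-r$. Consequently

$$
\|u\|\le\|r\|+\|\Phi_{\rm in}\|\le\|r\|+C\|K^{-1}\|\left(\|r\|+Q\delta\|u\|\right). \tag{26}
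$$

If $\|K^{-1}\|\le1/\theta$, the last term can be absorbed on the left. For a general $z=(u,\xi)$ with $Bz=(r_1,r_2)$, we have $\xi=\mathcal C^{-1}(\mathcal SWu+r_2)$ and $r=r_1+\mathcal R\mathcal C^{-1}r_2$. It follows that

$$
\|z\|\le Q\left(1+\|K^{-1}\|\right)\|Bz\|. \tag{27}
$$

Therefore $M\ge3\theta^2$ unless $Q(1+\|K^{-1}\|)>1/\theta$. By Eq. (22) and Markov's inequality, this exception has probability at most $Q\theta$ at each edge of the ideal run.

Suppose that it occurs at no edge of the cut. Then, after each rounding, the matrix being eliminated remains positive definite. Its pivots are positive definite, and its Schur corrections are bounded by its norm, which is at most $Q<1/\delta$. The first two reasons for giving up are thus excluded. The third requires $|U_e-P_e|\le4\theta$, which has probability at most $8\theta$ per edge. Summing over the cut,

$$
\Pr[\text{a stage gives up at precision }b]\le(Cnb)^C\,2^{-b}. \tag{28}
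$$

This probability is averaged over the earlier stages as well. That suffices for the bounds below, which use only linearity of expectation and union bounds.

We can now prove Theorem 1. By Eq. (28) every stage finishes with probability one, and it returns the ideal edges. The output therefore has distribution $P_B$. With $b_l=2^l\lceil\log_2(2n)\rceil$, the expected cost of a stage is at most

$$
Cnb_0^C+\sum_{l\ge0}Cn\,b_{l+1}^C\min\left\{1,(Cnb_l)^C2^{-b_l}\right\}=O\!\left(n\log^C(2n)\right). \tag{29}
$$

The periodic opening trials are independent and their expected number is at most three. The opening thus costs $O(L\log^CL)$ for either boundary condition. Round $r$, where $2^r<L$, has at most $3\cdot4^r$ stages, each with $n\le3L/2^r$. The total expected cost of the rounds is at most

$$
C\sum_{2^r<L}4^r\,\frac{L}{2^r}\log^C\frac{6L}{2^r}
=CL^2\sum_{2^r<L}\frac{2^r}{L}\log^C\frac{6L}{2^r}=O(N). \tag{30}
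$$

No factor of $\log N$ survives, because each rectangle works at a precision set by its own size. This proves Theorem 1.

For Theorem 2, drive the generator and the ideal simulator with the same noise. They agree unless one of $O(N+b)$ stages gives up, or all $b$ periodic opening trials are rejected. By Eq. (28), the probability of disagreement is at most

$$
C(N+b)(CLb)^C2^{-b}+(2/3)^b. \tag{31}
$$

This is at most $\varepsilon$, for every $T$, when $b$ is a sufficiently large multiple of $\log(N/\varepsilon)$. The probability of disagreement bounds the total variation distance, which gives Eq. (20). The level with squares of side $\ell$ has $O(\ell b^C)$ weights, shared among at most $(L/\ell)^2$ cells. Summing over dyadic $\ell$ and including the opening gives $O(Lb^C)$ weights and $O(Nb^C)$ operations. This proves Theorem 2.

In particular, every histogram of every observable is correct to within $\varepsilon$ in total variation. This includes the magnetization and energy histograms examined in [1].

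## V. Conclusion

We have shown that the square-lattice Ising model can be sampled exactly at constant expected cost per spin, uniformly through its phase transition. A transpose convolutional generator with about $\sqrt N$ weights, up to logarithmic factors, reproduces the whole family of Boltzmann distributions to any prescribed accuracy.

These results are analytical. We report no implementation, and the constants have not been optimized, so no speed advantage is claimed on small lattices. The weights are constructed, and we have not shown that adversarial training would find them. The proof also relies on uniform couplings and zero field. Finally, although the generator has only logarithmically many upsampling levels, each level treats its cuts sequentially, so the total depth is $L\,\mathrm{polylog}(N/\varepsilon)$. Whether the same accuracy can be reached in polylogarithmic depth is left open.
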